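# NORM ESTIMATES FOR SCATTERED CENTRES AND THE SHARP INGHAM INEQUALITY IN SEVEN DIMENSIONS

Claude

*Autonomous unpublished manuscript*

## Summary

How large can the inverse of a radial basis function interpolation matrix be when the centres are at least unit distance apart? Baxter answered this question for subsets of the integer grid and conjectured that the grid also provides the bound for scattered centres. We show that the grid bound fails in every dimension greater than one, and we determine what replaces it in dimension seven.

The rate at which the matrices become singular in the flat limit is governed by the critical radius in Ingham's inequality for exponential sums. This radius appears to have been known only on the line. We prove that in $\mathbb R^7$ it is exactly $3\pi$. We then show that the lattice $E_7^*$ gives the correct norm estimate, within an absolute constant, for every radial basis function of Schoenberg type. For the Gaussian and the multiquadric this estimate is asymptotically exact. The proof rests on an explicit Fourier eigenfunction on $\mathbb R^7\times\mathbb Z_2$, built from two Theta functions. The same function yields the sharp transference inequality for the covering radius in seven dimensions.

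## 1. Introduction

Interpolation by translates of a radial basis function $\varphi$ at centres $x_1,\dots,x_n\in\mathbb R^d$ requires the inversion of the matrix
$$A=\big(\varphi(\|x_j-x_k\|)\big)_{j,k=1}^n .$$
We call the centres *separated* if $\|x_j-x_k\|\ge1$ for $j\ne k$, the norm being Euclidean. For a class of functions that contains the multiquadric $(r^2+c^2)^{1/2}$, Baxter (1992, Chapter 4) proved that
$$\|A^{-1}\|_2\le\Big(\sum_{k\in\mathbb Z^d}|\hat\varphi(\pi e+2\pi k)|\Big)^{-1},\qquad e=[1,\dots,1]^T,\tag{1.1}$$
is the optimal bound for subsets of $\mathbb Z^d$. In his final chapter he conjectured that the bound for the grid would serve for arbitrary centres with the same separation. This can be read literally, or with a constant factor allowed. When $d=1$ the literal statement follows from the extremal functions of Carneiro, Littmann and Vaaler (2013).

Estimates for scattered centres go back to Narcowich and Ward (1991), Ball (1992) and Schaback (1995). They were improved by Diederichs and Iske (2019), and related bounds are given by Gabet, Ferreira Da Costa and Lee (2026). For $d>1$ these works do not determine even the exponential rate at which $\|A^{-1}\|_2$ can grow as $\varphi$ becomes flat. The obstacle is a problem about exponential sums. Let the *Ingham radius* $R_d$ be the infimum of those $R$ for which there is a constant $C>0$ such that
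$$\int_{\|\xi\|\le R}\Big|\sum_j y_je^{ix_j\xi}\Big|^2d\xi\ \ge\ C\sum_j|y_j|^2\tag{1.2}$$
for all finite separated sets and all coefficients. Ingham (1936) proved that $R_1=\pi$, and Kahane (1962) that $R_d$ is finite. The standard bounds are
$$\pi\sqrt d\le R_d\le 2j_{d/2-1},\tag{1.3}$$
where $j_\nu$ is the first positive zero of the Bessel function $J_\nu$. The lower bound comes from the grid, and Baxter's conjecture would make it an equality. For the upper bound see Komornik and Loreti (2005, Chapter 8). The optimal band-limited minorants of Carneiro and Littmann (2017) lead to the same Bessel zero. When $d=7$, (1.3) says that $8.31<R_7<11.53$.

Our principal result, Theorem 5.3, is the equation
$$R_7=3\pi.\tag{1.4}$$
As far as we know, no other value of $R_d$ with $d>1$ has been found. In Theorem 6.3 we obtain the constant as well as the exponent: for the multiquadric in $\mathbb R^7$,
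$$\sup\|A^{-1}\|_2=(1+o(1))\,\frac{3\pi}{56\sqrt2}\;c^{-7/2}e^{3\pi c},\qquad c\to\infty,\tag{1.5}$$
the supremum being taken over all finite separated sets. Subsets of a multiple of $E_7^*$ attain this asymptotic value, whereas (1.1) is only of order $c^{-7/2}e^{\sqrt7\pi c}$. Theorem 6.2 shows that the conjecture becomes true in $\mathbb R^7$, within an absolute constant, when the grid is replaced by this lattice.

To get below the Bessel zero we use the positivity of the spectrum of the sequence $(|y_j|)$ together with that of $(y_j)$. This leads to a linear programming bound for two species of points, in the manner of Cohn and Elkies (2003) and de Laat, de Oliveira Filho and Vallentin (2014). We solve it exactly by the contour integral method of Viazovska (2017). The modular form that we need was found by combining one of her forms with the form used by Cohn and Gonçalves (2019) in twelve dimensions, but we verify its properties directly.

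Section 2 relates norm estimates to (1.2). Sections 3 and 4 construct the eigenfunction, and Sections 5 and 6 prove (1.4) and (1.5). Section 7 disproves the literal conjecture in every dimension $d\ge2$.

We write $x\xi$ for the inner product and $Y(\xi)=\sum_jy_je^{ix_j\xi}$. Coefficients are real from now on. This loses nothing, because the integral of $|Y|^2$ against an even weight is the sum of the integrals for the real and imaginary parts of $y$. The letter $C$ denotes positive constants that may change from line to line.

## 2. Gaussian forms and lattices

For $\lambda>0$ we define
$$Q_\lambda(y)=\sum_{j,k}y_jy_ke^{-\lambda\|x_j-x_k\|^2}=(4\pi\lambda)^{-d/2}\int_{\mathbb R^d}|Y(\xi)|^2e^{-\|\xi\|^2/4\lambda}\,d\xi.\tag{2.1}$$
Let $\gamma_d(\lambda)$ be the infimum of $Q_\lambda(y)$ over all finite separated sets and all unit vectors $y$. Clearly $0\le\gamma_d\le1$.

**Lemma 2.1.** *For separated centres we have*
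$$\big|Q_\lambda(y)-\|y\|^2\big|\le\|y\|^2\sum_{l\ge1}(2l+3)^de^{-\lambda l^2}.$$
*Further, $R_d$ is finite.*

*Proof.* By comparison of volumes, at most $(2r+1)^d$ centres lie within distance $r$ of a given centre. The estimate follows from $|y_jy_k|\le(y_j^2+y_k^2)/2$.

Now fix $\lambda$ so large that $Q_\lambda(y)\ge\|y\|^2/2$. The region $\|\xi\|>R$ contributes at most $2^{d/2}e^{-R^2/8\lambda}Q_{2\lambda}(y)$ to (2.1). This is at most $\|y\|^2/4$ for large $R$, which gives (1.2). ∎

**Proposition 2.2.** *We have $-4\lambda\log\gamma_d(\lambda)\to R_d^2$ as $\lambda\to0$.*

*Proof.* If $R>R_d$, then (1.2) and (2.1) give
$$\gamma_d(\lambda)\ge C\lambda^{-d/2}e^{-R^2/4\lambda},\qquad\lambda>0.\tag{2.2}$$
If $R<R_d$, then there are unit vectors for which the integral in (1.2) is arbitrarily small. For $\lambda\le1/4$ the rest of the integral in (2.1) is at most
$$e^{R^2-R^2/4\lambda}\int|Y|^2e^{-\|\xi\|^2}d\xi\le Ce^{-R^2/4\lambda},$$
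by Lemma 2.1. Thus the reverse of (2.2) holds for these $R$ and $\lambda$. ∎

**Definition 2.3.** Fix an integer $m\ge0$, and call $y$ *admissible* if $\sum_jy_jp(x_j)=0$ for all polynomials $p$ of degree less than $m$. We say that $\varphi$ is of *Schoenberg type* if there is a nonzero positive measure $\alpha$ on $(0,\infty)$, with $\int\min(1,\lambda^m)\,d\alpha<\infty$, such that
$$y^TAy=\int_0^\infty Q_\lambda(y)\,d\alpha(\lambda)\tag{2.3}$$
for all centres and all admissible $y$. We let $\Gamma_d(\varphi)$ be the infimum of (2.3) over all finite separated sets and all admissible unit vectors.

This class contains the Gaussian and the inverse multiquadric with $m=0$, and the thin plate spline with $m=2$ (Micchelli (1986)). It contains the negative of the multiquadric with $m=1$ and
$$d\alpha(\lambda)=(4\pi\lambda^3)^{-1/2}e^{-c^2\lambda}\,d\lambda;\tag{2.4}$$
see the appendix to Chapter 4 of Baxter (1992).

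Upper bounds on $\Gamma_d$ are supplied by lattices. Let $\Lambda$ be a separated lattice of covolume $V$, with dual lattice $\Lambda^*$. Let $\epsilon(x)=e^{i\eta x}$ be a homomorphism of $\Lambda$ onto $\{\pm1\}$. The Poisson summation formula gives
$$\theta(\lambda):=\sum_{x\in\Lambda}\epsilon(x)e^{-\lambda\|x\|^2}=V^{-1}(\pi/\lambda)^{d/2}\sum_{k\in\Lambda^*}e^{-\|\eta+2\pi k\|^2/4\lambda}>0.\tag{2.5}$$

**Lemma 2.4.** *If $\varphi$ is of Schoenberg type, then $\Gamma_d(\varphi)\le\int\theta\,d\alpha$. Indeed, for every $\delta>0$ there is a two-dimensional space of admissible vectors, on a finite subset of $\Lambda$, in which $y^TAy\le(\int\theta\,d\alpha+\delta)\|y\|^2$.*

*Proof.* Let $w$ equal $n^{-d/2}\epsilon$ on a box of $n\times\dots\times n$ lattice points, and zero elsewhere. Choose $h\in\Lambda$ with $\epsilon(h)=-1$. Obtain $y$ from $w$ by applying the operator $w\mapsto(w-w(\cdot-h))/2$ exactly $p=m+d$ times. Then $y$ is admissible, its entries are at most $n^{-d/2}$ in modulus, and it differs from $w$ at $O(n^{d-1})$ points. Hence $\|y\|\to1$ and $Q_\lambda(y)\to\theta(\lambda)$ as $n\to\infty$.

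Each difference multiplies the exponential sum by a factor $O(\|\xi\|)$. So (2.1) and Lemma 2.1 give $Q_\lambda(y)\le C\lambda^pQ_{2\lambda}(w)\le C\lambda^m$ for $\lambda\le1$, and $Q_\lambda(y)\le C$ for $\lambda\ge1$. By dominated convergence, $y^TAy\to\int\theta\,d\alpha$.

Finally, fix a large $n$ and consider the span of $y$ and a distant lattice translate of $y$. Their Gaussian cross term is bounded by $Q_\lambda(y)$ and tends to zero as the translation grows. Dominated convergence applies again. ∎

**Example 2.5.** For $\mathbb Z^d$ with $\eta=\pi e$ we have $\theta=\vartheta^d$, where $\vartheta(\lambda)=\sum_k(-1)^ke^{-\lambda k^2}$. By (2.5), $\int\vartheta^d\,d\alpha$ is the sum in (1.1). Thus the literal conjecture asserts that $\Gamma_d(\varphi)=\int\vartheta^d\,d\alpha$. Also $\gamma_d\le\vartheta^d$, so Proposition 2.2 gives $R_d\ge\pi\sqrt d$.

**Example 2.6.** The lattice $E_7^*$ consists of the vectors $k/\sqrt2$ for which $k\in\mathbb Z^7$ reduces modulo 2 to a word of the Hamming code (Conway and Sloane (1999)). Its covolume is $1/\sqrt2$. Its dual $E_7$ is the sublattice of index two given by the words of even weight. Squared lengths lie in $2\mathbb Z$ on $E_7$ and in $\frac32+2\mathbb Z$ on the other coset, which has 56 vectors of squared length $\frac32$.

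Give the two cosets opposite signs and scale by $\sqrt{2/3}$, so that the lattice is separated. Then (2.5) becomes
$$\theta_*(\lambda)=\sqrt2\Big(\frac{3\pi}{2\lambda}\Big)^{7/2}\sum_{k\in E_7^*\setminus E_7}e^{-3\pi^2\|k\|^2/2\lambda}\sim56\sqrt2\Big(\frac{3\pi}{2\lambda}\Big)^{7/2}e^{-9\pi^2/4\lambda}\tag{2.6}$$
as $\lambda\to0$. Since $\gamma_7\le\theta_*$, we obtain $R_7\ge3\pi$.

## 3. Theta functions

For $z$ in the upper half plane we set
$$a(z)=\sum_{k\in\mathbb Z}e^{2\pi ik^2z},\qquad b(z)=\sum_{k\in\mathbb Z}e^{2\pi i(k+1/2)^2z},\qquad M=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}.$$
Pairs are regarded as column vectors with components indexed by $s=0,1$, and powers of $z/i$ take their principal values. The definitions and the Poisson summation formula give
$$(a,b)(z+1)=(a,ib)(z),\qquad(a,b)(-1/z)=(z/i)^{1/2}M\,(a,b)(z).\tag{3.1}$$
Jacobi's product formula shows that $a$ has no zeros (Whittaker and Watson (1927), Section 21.3). By (3.1) the same is true of $a\pm b$, $a\pm ib$ and $b$. Therefore the following pairs of functions are holomorphic:
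$$\psi=\frac{(a^2-b^2)^2}{(a^2+b^2)^3}\Big(\frac{5a^2+b^2}{a^3},\ \frac{a^2+5b^2}{b^3}\Big),$$
$$\chi=\frac{(a^2+b^2)^2}{(a^2-b^2)^3}\Big(\frac{5a^2-b^2}{a^3},\ \frac{a^2-5b^2}{b^3}\Big),$$
$$\omega=\frac{16a^2b^2}{(a^4-b^4)^3}\Big(a(3a^4+5b^4),\ -b(5a^4+3b^4)\Big).$$
We put $\beta_0=0$ and $\beta_1=\frac32$, and we define an involution on pairs of functions by
$$(Sh)(z)=(z/i)^{3/2}Mh(-1/z).$$

**Lemma 3.1.** *The following equations hold.*

(i) $\chi_s(z)=e^{\pi i\beta_s}\psi_s(z+1)=e^{-\pi i\beta_s}\psi_s(z-1)$.

(ii) $\chi=\psi+\omega$.

(iii) $S\psi=\omega$, $S\omega=\psi$ *and* $S\chi=\chi$.

*Proof.* Part (i) is the substitution of $\pm ib$ for $b$. With $p=a^2$ and $q=b^2$, part (ii) reduces to the identities
$$(p+q)^5(5p-q)-(p-q)^5(5p+q)=16p^3q(3p^2+5q^2),$$
$$(p+q)^5(p-5q)-(p-q)^5(p+5q)=-16pq^3(5p^2+3q^2).$$

For (iii), note that $\psi$ is homogeneous of degree $-3$ in $(a,b)$. By (3.1), we obtain $S\psi$ by replacing $(a,b)$ by $M(a,b)$ and then multiplying by $M$. Its two components are therefore
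$$\frac{8a^2b^2}{(a^2+b^2)^3}\Big[\frac{3a^2+4ab+3b^2}{(a+b)^3}\pm\frac{3a^2-4ab+3b^2}{(a-b)^3}\Big].$$
Now
$$(3a^2+4ab+3b^2)(a-b)^3=3a^5-5a^4b+5ab^4-3b^5 .$$
Taking the even and odd parts in $b$ gives $S\psi=\omega$. The other two equations follow from $S^2=1$ and (ii). ∎

**Lemma 3.2.** *We have $\psi_0(it)>0$ and $\psi_1(it)>0$ for $t>0$. As $t=\operatorname{Im}z\to\infty$, uniformly in $\operatorname{Re}z$,*
$$\psi_s,\chi_s=O(e^{\pi\beta_st}),\qquad\omega=O(e^{-\pi t}),\qquad\psi_1(it)=\tfrac18e^{3\pi t/2}\big(1+O(e^{-\pi t})\big).$$
*Moreover, $\psi(w)=O(e^{-\pi/(2|w|)})$ as $w\to0$ in the sector $\operatorname{Im}w\ge|w|/2$.*

*Proof.* On the imaginary axis $a$ and $b$ are positive and unequal. The estimates at infinity follow from $a=1+O(e^{-2\pi t})$ and $b=2e^{\pi iz/2}(1+O(e^{-4\pi t}))$. The last assertion follows from $\psi=S\omega$, because $\operatorname{Im}(-1/w)\ge1/(2|w|)$ in the sector. ∎

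## 4. A Fourier eigenfunction

Let $\mathcal S$ be the space of pairs $H=(H_0,H_1)$ of functions on $[0,\infty)$ such that each $H_s(\|x\|^2)$ is a Schwartz function on $\mathbb R^7$. We define $\mathcal FH\in\mathcal S$ by
$$(\mathcal FH)(\|\xi\|^2)=M\int_{\mathbb R^7}H(\|x\|^2)e^{-2\pi ix\xi}\,dx.$$
This is the Fourier transform of the group $\mathbb R^7\times\mathbb Z_2$, restricted to radial functions.

**Theorem 4.1.** *There is a real $F\in\mathcal S$ with the following properties.*

(i) $\mathcal FF=-F$.

(ii) $F_0(u)\ge0$ *for all* $u\ge0$, *with equality exactly when* $u=0,2,4,\dots$.

(iii) $F_1(u)\ge0$ *for* $u\ge\frac32$, *with equality in this range exactly when* $u=\frac32,\frac72,\frac{11}2,\dots$. *Further,* $F_1'(\frac32)=\pi/8$.

*Proof.* Write $E=e^{\pi iuz}$ and define
$$iF(u)=2\int_0^i\psi E\,dz-\int_1^i\chi E\,dz-\int_{-1}^i\chi E\,dz-2\int_i^{i\infty}\omega E\,dz.\tag{4.1}$$
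The first and last paths lie on the imaginary axis, and the other two are arcs of the unit circle.

Let $t=\operatorname{Im}z$, so that $|E|=e^{-\pi ut}$. By Lemmata 3.1(i) and 3.2, the factor multiplying $E$ is $O(e^{-C/t})$ on the three finite paths and $O(e^{-\pi t})$ on the fourth. Hence $F$ is smooth on $[0,\infty)$, and $F$ and all its derivatives decay faster than any power of $u$. Thus $F\in\mathcal S$. It is also analytic for $\operatorname{Re}u>0$.

The same bounds allow us to take Fourier transforms under the integral signs. The transform of $e^{\pi i\|x\|^2z}$ is $(z/i)^{-7/2}e^{-\pi i\|\xi\|^2/z}$. If $P$ is one of the paths and $P'$ is its image under $z\mapsto-1/z$, then this change of variable gives
$$\mathcal F\int_PhE\,dz=-\int_{P'}(Sh)E\,dz.$$
The map $z\mapsto-1/z$ exchanges the two arcs, and it takes the path from $0$ to $i$ to the path from $i\infty$ to $i$. By Lemma 3.1(iii), $\mathcal F$ therefore exchanges the first and last terms of (4.1), and also the two middle terms, with a change of sign in each case. This proves (i).

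Now let $u>\beta_s$. Substituting $\omega=\chi-\psi$ in (4.1), we find
$$iF_s(u)=2\int_0^{i\infty}\psi_sE\,dz-\int_1^{1+i\infty}\chi_sE\,dz-\int_{-1}^{-1+i\infty}\chi_sE\,dz.$$
Here we have moved two paths to vertical lines, which Lemma 3.2 permits both at infinity and near $\pm1$. By Lemma 3.1(i), the last two integrals are $e^{\pm\pi i(u-\beta_s)}\int_0^{i\infty}\psi_sE\,dz$. Consequently
$$F_s(u)=4\sin^2\frac{\pi(u-\beta_s)}2\int_0^\infty\psi_s(it)e^{-\pi ut}\,dt,\qquad u>\beta_s.\tag{4.2}$$
The integral is positive, which gives the signs and the zeros for $u>\beta_s$. By analyticity $F$ is real everywhere. Since $\psi_0(it)$ is bounded, (4.2) gives $F_0(u)=O(u)$ as $u\downarrow0$, so $F_0(0)=0$. Finally, the asymptotic formula for $\psi_1$ gives $F_1(u)\sim\frac\pi8(u-\frac32)$ as $u\downarrow\frac32$. ∎

## 5. The Ingham radius in seven dimensions

**Definition 5.1.** A *Poisson system* consists of four positive measures $\mu_0,\mu_1,\nu_0,\nu_1$ on $[0,\infty)$, of polynomial growth, such that $\mu_1$ vanishes on $[0,\frac32)$ and
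$$\sum_s\int H_s\,d\mu_s=\sum_s\int(\mathcal FH)_s\,d\nu_s,\qquad H\in\mathcal S.\tag{5.1}$$

Such systems arise as follows. Let $\tau$ be a finite real measure on $\mathbb R^7$ whose positive and negative parts have supports at distance at least 1. Let $\mu_0$ be the image of $|\tau|\times|\tau|$ under $(x,x')\mapsto\frac32\|x-x'\|^2$, restricted to pairs of equal sign. Define $\mu_1$ in the same way, using pairs of opposite sign. With $\hat\tau(\xi)=\int e^{-ix\xi}d\tau(x)$, put
$$\int h\,d\nu_1=2^{-1/2}(6\pi^2)^{-7/2}\int_{\mathbb R^7}h\Big(\frac{\|\xi\|^2}{6\pi^2}\Big)|\hat\tau(\xi)|^2\,d\xi,\tag{5.2}$$
and define $\nu_0$ by the same formula with $|\tau|$ in place of $\tau$.

The left side of (5.1) is the integral of $(H_0+H_1)/2$ against $|\tau|\times|\tau|$ plus the integral of $(H_0-H_1)/2$ against $\tau\times\tau$. Fourier inversion turns these into the two terms on the right side. Thus we have a Poisson system. We note that $u=\frac32$ corresponds to $\|\xi\|=3\pi$ in (5.2).

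**Proposition 5.2.** *Every Poisson system satisfies*
$$\int F_1\,d\nu_1\le0.\tag{5.3}$$
*Suppose in addition that $\mu_0(\{0\})=1$ and that $\nu_1$ vanishes on $[0,\frac32)$. Then $\mu_s=\nu_s$, these measures are supported by $\beta_s+2\mathbb Z$, and*
$$\mu_0(\{2\})=126,\qquad\mu_1(\{\tfrac32\})=56.$$

*Proof.* Setting $H=F$ in (5.1), we obtain
$$\int F_0\,d\mu_0+\int F_1\,d\mu_1+\int F_0\,d\nu_0+\int F_1\,d\nu_1=0.$$
The first three terms are non-negative by Theorem 4.1, which proves (5.3). Under the additional hypotheses the fourth is non-negative too. Hence all four vanish, and $\mu_s$ and $\nu_s$ are supported by $\{\beta_s,\beta_s+2,\dots\}$.

Let $\Theta_s(z)=\int e^{\pi iuz}d\mu_s(u)$ and $\tilde\Theta_s(z)=\int e^{\pi iuz}d\nu_s(u)$. Applying (5.1) to Gaussians gives
$$\tilde\Theta(-1/z)=(z/i)^{7/2}M\Theta(z).$$
We take scalar products with the pairs
$$g_4=(a,b),\qquad g_6=(a^5-5ab^4,\ b^5-5a^4b).$$
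Direct substitution of (3.1) shows that $g_6(-1/z)=-(z/i)^{5/2}Mg_6(z)$. So for $k=4,6$ the functions $h_k=g_k^T\Theta$ and $\tilde h_k=g_k^T\tilde\Theta$ satisfy $\tilde h_k(-1/z)=z^kh_k(z)$. Because of the supports of the measures, both are power series in $e^{2\pi iz}$.

Thus, in weight $k$, the map $z\mapsto-1/z$ exchanges $h_k$ and $\tilde h_k$, while $z\mapsto z+1$ fixes them. The product of these maps has order three in the modular group, so $h_k=\tilde h_k$. Since $\det(g_4,g_6)=6ab(b^4-a^4)\ne0$, we deduce that $\Theta=\tilde\Theta$, that is $\mu_s=\nu_s$.

Further, $h_k$ is a modular form of level one with constant term 1. It is therefore the Eisenstein series of weight $k$, whose next coefficient is $240$ for $k=4$ and $-504$ for $k=6$ (Serre (1973), Chapter VII). Writing $N_0=\mu_0(\{2\})$ and $N_1=\mu_1(\{\frac32\})$, we get
$$N_0+2+2N_1=240,\qquad N_0-70-10N_1=-504.$$
Hence $N_0=126$ and $N_1=56$. ∎

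**Theorem 5.3.** *In $\mathbb R^7$, inequality (1.2) holds for every $R>3\pi$ and fails for every $R<3\pi$. That is, $R_7=3\pi$.*

*Proof.* Example 2.6 deals with $R<3\pi$. Let $R>3\pi$. For $1\le\rho\le R/3\pi$ the centres $\rho x_j$ are separated, so (5.3) applies to $\tau=\sum y_j\delta_{\rho x_j}$. After a change of variable it reads
$$\int F_1\Big(\frac{\|\xi\|^2}{6\pi^2\rho^2}\Big)|Y(\xi)|^2\,d\xi\le0.$$
Integration over $\rho$ gives $\int W|Y|^2d\xi\le0$, where $W$ is a bounded continuous function that depends only on $R$. By Theorem 4.1(iii), $W(\xi)>0$ whenever $\|\xi\|\ge R$. Hence, for every $R'>R$,
$$\int_{R\le\|\xi\|\le R'}|Y|^2\,d\xi\le C(R,R')\int_{\|\xi\|\le R}|Y|^2\,d\xi.$$
By Lemma 2.1 we can choose $R'$ so that (1.2) holds with radius $R'$. It then holds with radius $R$. ∎

We mention three consequences before returning to matrices. The first improves the upper bounds $8.99$ and $10.27$ that (1.3) gives in dimensions five and six. With Proposition 2.2, it also shows that for $d\ge7$ no constant factor can repair the grid bound for Gaussians.

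**Corollary 5.4.** *We have $R_5\le\sqrt7\pi$ and $R_6\le\sqrt8\pi$, while $R_d\ge\pi\sqrt{d+2}$ for $d\ge7$.*

*Proof.* It suffices to prove that $R_{d+1}^2\ge R_d^2+\pi^2$. Let $R<R_d$ and $R'<\pi$. Take unit vectors on separated sets in $\mathbb R^d$ and in $\mathbb R$ for which the integrals (1.2), with radii $R$ and $R'$, are less than $\delta$. Their tensor product is a unit vector on a separated set. A point $(\xi,\xi')$ of the ball of radius $(R^2+R'^2)^{1/2}$ satisfies $\|\xi\|\le R$ or $|\xi'|\le R'$. Integrals of $|Y|^2$ over fixed balls are bounded, by (2.1) and Lemma 2.1. So the integral for the tensor product over this ball is at most $C\delta$. ∎

Only points of opposite sign had to be separated in (5.3). This gives a sharp oscillation theorem for measures with a spectral gap.

**Corollary 5.5.** *Let $\tau\ne0$ be a real measure on $\mathbb R^7$ whose total variation on unit balls is uniformly bounded. If $\hat\tau$ vanishes for $\|\xi\|<R$, then the supports of the positive and negative parts of $\tau$ are at distance at most $3\pi/R$. The constant $3\pi$ is optimal.*

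*Proof.* Otherwise we may rescale so that the distance is at least 1 and $R>3\pi$. Let $w\ge0$ be a nonzero Schwartz function whose transform is supported in $\|\xi\|<R-3\pi$. Then $w\tau$ is a finite measure whose transform vanishes for $\|\xi\|\le3\pi$. By (5.3) and Theorem 4.1(iii), its transform vanishes almost everywhere. Thus $w\tau=0$ for every translate of $w$, a contradiction. The signed lattice of Example 2.6 gives equality. ∎

For a lattice $L$, let $\ell(L)$ be the length of a shortest nonzero vector and let $\operatorname{cov}(L)$ be the covering radius. Banaszczyk (1993) proved that $\ell(L)\operatorname{cov}(L^*)\le d/2$ in $\mathbb R^d$.

**Corollary 5.6.** *Every lattice $L\subset\mathbb R^7$ satisfies $\ell(L)\operatorname{cov}(L^*)\le\frac32$. Equality holds if and only if $L$ is similar to $E_7^*$.*

*Proof.* Scale so that $\ell(L)^2=\frac32$, and let $V$ be the covolume. Suppose that $\|k+t\|^2\ge\frac32$ for all $k\in L^*$. By Poisson summation, the measures
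$$\mu_0=\sum_{x\in L}\cos^2(\pi xt)\,\delta_{\|x\|^2},\qquad\mu_1=\sum_{x\in L}\sin^2(\pi xt)\,\delta_{\|x\|^2},\qquad\nu_s=\frac1{\sqrt2V}\sum_{k\in L^*}\delta_{\|k+st\|^2}$$
form a Poisson system, and all the hypotheses of Proposition 5.2 hold. So $\nu_1(\{\frac32\})>0$, and the squared distance from $t$ to $L^*$ is exactly $\frac32$. This proves the inequality.

In the case of equality such a point $t$ exists, and $\nu_0(\{0\})=1$ gives $V=1/\sqrt2$. The supports of $\mu_0$ and $\mu_1$ are disjoint, so $2xt\in\mathbb Z$ for all $x\in L$. Hence $L_0=\{x\in L:xt\in\mathbb Z\}$ is an even lattice of covolume $\sqrt2$ with 126 roots. By the classification of root systems it is $E_7$. For $x\in L$ and $r\in L_0$ we have $\|x+r\|^2-\|x\|^2\in2\mathbb Z$, so $xr\in\mathbb Z$. Thus $L\subset E_7^*$, and the covolumes agree. Conversely, every point of $E_7^*\setminus E_7$ is at squared distance $\frac32$ from $E_7$. ∎

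## 6. Norm estimates in seven dimensions

**Theorem 6.1.** *We have $\gamma_7(\lambda)/\theta_*(\lambda)\to1$ as $\lambda\to0$.*

*Proof.* For a unit vector $y$ on a separated set, consider the Poisson system of $\tau=\sum y_j\delta_{x_j}$. Put $T=3\pi^2/2\lambda$ and $v=\frac32-u$. Equations (2.1) and (5.2) give
$$Q_\lambda(y)=\sqrt2\Big(\frac{3\pi}{2\lambda}\Big)^{7/2}e^{-9\pi^2/4\lambda}\,I,\qquad I=\int e^{Tv}\,d\nu_1(u).\tag{6.1}$$
In view of (2.6) and the inequality $\gamma_7\le\theta_*$, it is enough to prove the following. Along any sequence of sets, vectors and parameters for which $T\to\infty$ and $I$ converges to a finite limit, that limit is at least 56.

The four measures give mass at most $CU^{7/2}$ to $[0,U]$ for $U\ge1$, uniformly along the sequence. For $\mu_s$ this is the counting argument of Lemma 2.1. For $\nu_s$ we use
$$\nu_s([0,U])\le e\int e^{-u/U}d\nu_s .$$
The right side is a constant multiple of $U^{7/2}Q_{3\pi^2U/2}$, evaluated at $y$ or at $(|y_j|)$, and Lemma 2.1 applies.

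We may therefore pass to a subsequence along which the measures converge vaguely, and the limit is a Poisson system. Every $\mu_0$ equals $\delta_0$ on $[0,\frac32)$, so the limit does too. Moreover,
$$\nu_1([0,\tfrac32-\delta])\le Ie^{-T\delta}\to0\tag{6.2}$$
for each $\delta>0$. Thus the second part of Proposition 5.2 applies to the limit. If $0<\delta<1$ and $J=[\frac32-\delta,\frac32+\delta]$, we conclude that $\nu_1(J)\to56$.

It remains to show that this mass cannot lie, on average, to the right of $\frac32$. We have $F_1\ge0$ to the right of $J$, so (5.3) and (6.2) give $\int_JF_1\,d\nu_1\le Ce^{-T\delta}$. On $J$ we have $|F_1(u)+\pi v/8|\le C\delta|v|$, with $C$ independent of $\delta$. Hence
$$\int_Jv\,d\nu_1\ge-C\delta\int_J|v|\,d\nu_1-Ce^{-T\delta}.$$
Now $|v|=2\max(v,0)-v$ and $T\max(v,0)\le e^{Tv}$. Therefore
$$(1-C\delta)\,T\int_Jv\,d\nu_1\ge-2C\delta I-CTe^{-T\delta}.$$
Since $I\ge\nu_1(J)+T\int_Jv\,d\nu_1$, the limit of $I$ is at least $56-O(\delta)$. We let $\delta\to0$. ∎

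**Theorem 6.2.** *There is an absolute constant $\kappa>0$ such that every function $\varphi$ of Schoenberg type satisfies*
$$\kappa\int\theta_*\,d\alpha\le\Gamma_7(\varphi)\le\int\theta_*\,d\alpha.$$

*Proof.* The upper bound is Lemma 2.4. By (2.3) we have $\Gamma_7(\varphi)\ge\int\gamma_7\,d\alpha$, so it suffices to bound $\gamma_7/\theta_*$ away from zero. This ratio tends to 1 as $\lambda\to0$ by Theorem 6.1, and as $\lambda\to\infty$ by Lemma 2.1. On compact intervals we use (2.2). ∎

**Theorem 6.3.** *For the multiquadric in $\mathbb R^7$, the supremum of $\|A^{-1}\|_2$ over all finite separated sets satisfies (1.5). So does the supremum over finite subsets of $\sqrt{2/3}\,E_7^*$.*

*Proof.* Let $\alpha$ be the measure (2.4) and put $\sigma=\int\theta_*\,d\alpha$. Let $\Gamma$ be the value of $\Gamma_7$ for the negative of the multiquadric. For fixed $\lambda_0>0$, the range $\lambda>\lambda_0$ contributes $O(e^{-c^2\lambda_0})$ to $\sigma$, while the range $\lambda<\lambda_0/2$ contributes at least $Ce^{-c^2\lambda_0/2}$. Since $\int\gamma_7\,d\alpha\le\Gamma\le\sigma$, Theorem 6.1 gives $\Gamma\sim\sigma$ as $c\to\infty$.

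For the same reason we may replace $\theta_*$ by its asymptotic form (2.6). The resulting integral is a modified Bessel function:
$$\sigma\sim\frac{56\sqrt2}{\sqrt{4\pi}}\Big(\frac{3\pi}2\Big)^{7/2}\int_0^\infty\lambda^{-5}e^{-9\pi^2/4\lambda-c^2\lambda}\,d\lambda=\frac{112}{\sqrt3\,\pi}\,c^4K_4(3\pi c)\sim\frac{56\sqrt2}{3\pi}\,c^{7/2}e^{-3\pi c}.$$

We pass to eigenvalues by Ball's argument, as in Section 4.4 of Baxter (1992). A single centre gives $\|A^{-1}\|_2=1/c$, so let $n\ge2$. Let $\zeta_1\ge\dots\ge\zeta_n$ be the eigenvalues of $A$. We have $y^TAy\le-\Gamma\|y\|^2$ on a hyperplane, so the minimax theorem gives $\zeta_2\le-\Gamma$. The trace is positive, so $\zeta_1\ge\Gamma$. Hence $\|A^{-1}\|_2\le1/\Gamma$.

Conversely, for every $\delta>0$, the two-dimensional space of Lemma 2.4 provides a subset of the lattice for which $-\sigma-\delta\le\zeta_2<0$. Thus both suprema lie between $1/\sigma$ and $1/\Gamma$. ∎

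## 7. The grid in other dimensions

We now show that the literal conjecture fails whenever $d\ge2$.

**Theorem 7.1.** *If $d\ge3$, then $\Gamma_d(\varphi)<\int\vartheta^d\,d\alpha$ for every $\varphi$ of Schoenberg type.*

*Proof.* The body-centred cubic lattice $\frac2{\sqrt3}\big(\mathbb Z^3\cup(\mathbb Z^3+\frac12e)\big)$ is separated. Give its two cosets opposite signs, and let $\theta$ be the function (2.5). We claim that $\theta<\vartheta^3$ for all $\lambda$. The theorem then follows by applying Lemma 2.4 to the product of this lattice with $\mathbb Z^{d-3}$.

First let $\lambda\ge3.6$ and $q=e^{-\lambda}$. Then $q^{1/3}<0.302$, and
$$\theta=\Big(\sum_kq^{4k^2/3}\Big)^3-\Big(\sum_kq^{(2k+1)^2/3}\Big)^3\le1+6.2\,q^{4/3}-8q<1-6q\le(1-2q)^3\le\vartheta^3.$$

Next let $\lambda\le3.6$ and $p=e^{-3\pi^2/4\lambda}$, so that $p^2<0.0164$. Let $s_0$ and $s_1$ be the sums of $p^{k^2}$ over the even and the odd integers. Then $s_0^2<1.0011$ and $s_1<2.0001p$. The frequencies in (2.5) are the vectors $\sqrt3\pi k$, where $k\in\mathbb Z^3$ has odd coordinate sum. Hence
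$$(\lambda/\pi)^{3/2}\theta=\frac{3\sqrt3}4\big(3s_0^2s_1+s_1^3\big)<\frac{3\sqrt3}4\cdot6.14\,p<8p\le(\lambda/\pi)^{3/2}\vartheta^3.\qquad∎$$

In the plane we use a set that is not a lattice.

**Theorem 7.2.** *We have $\gamma_2(\lambda)<\vartheta(\lambda)^2$ for all sufficiently large $\lambda$.*

*Proof.* Identify the plane with $\mathbb C$ and put $\zeta=e^{2\pi i/5}$. Consider the points $k\zeta^j+l\zeta^{j+1}$, where $k,l\ge0$ are integers and $0\le j\le4$. They lie in five closed sectors bounded by five rays. We call $k+l$ the level of the point.

Two points of one sector are at distance at least 1, with equality only if they differ by $\pm\zeta^j$ or $\pm\zeta^{j+1}$. A point that is not on a given ray is at distance at least $\sin72^\circ$ from it. If two points share no sector, then the segment joining them meets a ray that contains neither, so their distance is at least $2\sin72^\circ>1$. Thus the set is separated.

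Join the points at unit distance. The origin has five neighbours and every other point has four. All edges join consecutive levels, and there are $10n+5$ edges between levels $n$ and $n+1$. Since $\sum1/(10n+5)$ diverges, there is a finitely supported sequence $f$ with $f(0)=1$ and
$$D=\sum_{n\ge0}(10n+5)\big(f(n)-f(n+1)\big)^2<1.$$
Indeed, we can take the differences proportional to $1/(10n+5)$ on a long initial interval.

Let $y=(-1)^nf(n)$ on level $n$. Summing $2|y_jy_k|=y_j^2+y_k^2-(|y_j|-|y_k|)^2$ over the edges gives
$$Q_\lambda(y)=\|y\|^2-\big(4\|y\|^2+1-D\big)e^{-\lambda}+o(e^{-\lambda}),\qquad\lambda\to\infty.$$
On the other hand, $\vartheta^2=1-4e^{-\lambda}+o(e^{-\lambda})$. ∎

## 8. Discussion

Dimension seven is special because $E_7$ is an even lattice of index two in its dual, just as $\sqrt2\,\mathbb Z$ is on the line. The two cosets match the two signs of a real coefficient, and the squared lengths in each coset lie in a progression of step two. This is what allows the factor $\sin^2$ in (4.2) to supply all the required zeros. We have no corresponding construction in any other dimension greater than one.

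Several questions remain open. We have not proved that $\kappa=1$ in Theorem 6.2, that is, that $E_7^*$ is exactly the worst set of centres for each fixed $\varphi$. Our planar example concerns narrow Gaussians, and it does not decide whether (1.1) holds for the multiquadric on separated subsets of $\mathbb R^2$. Finally, the examples of Section 7 do not change the exponential rate. It is therefore still possible that $R_2=\sqrt2\pi$ and $R_3=\sqrt3\pi$, in which case the grid would predict the correct rate in the two dimensions where these methods are used most.
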